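\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Finiteness theorems for almost all representations\\ of simple groups}
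\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Janbazi and Shankar proved that ternary forms of a given degree with good reduction outside a finite set of places lie in finitely many orbits. We extend this to all but finitely many irreducible representations of every split simple group of rank at least $2$. The plane curve is replaced by a curve of high-contact lines, and the discriminant by the discriminant of that curve. In particular, we obtain Birch--Merriman theorems for forms of degree at least $2n-4$ in $n$ variables, and for every irreducible representation of $\GL_3$ of dimension other than $1$, $3$ and $8$. We also show that the corresponding statement for the classical discriminant is false for infinitely many irreducible representations of $\GL_3$.
\end{abstract}

\section{Introduction}

Let $K$ be a number field. Birch and Merriman \cite{BM} showed that binary forms over $\cO_K$ of a given degree and a given nonzero discriminant lie in finitely many $\GL_2(\cO_K)$-orbits. Janbazi and Shankar \cite{JS} obtained the same conclusion for ternary forms, along with a related result for one more representation of $\GL_3$, of dimension $27$. Here we show that their results are cases of a theorem which holds for almost every irreducible representation of a split simple group.

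We start with $\GL_n$, where $n\geq 3$. Consider the variety of pairs $(x,\ell)$, where $\ell$ is a line in $\PP^{n-1}$ and $x$ is a point of $\ell$. For a ring $R$, let $V_{a,b}(R)$ be the module of forms over $R$ on this variety that have degree $a$ in the Pl\"ucker coordinates of $\ell$ and degree $b$ in $x$. Over $\C$, this is the irreducible representation of highest weight $(a+b,a,0,\ldots,0)$. In particular, $V_{0,b}$ is the space of forms of degree $b$ in $n$ variables.

We define the \emph{contact curve} of $v\in V_{a,b}$ to be the scheme
\[
C_v=\{(x,\ell): \text{the restriction of $v$ to $\ell$ vanishes to order at least $2n-4$ at $x$}\}.
\]
For a ternary form of nonzero discriminant, $C_v$ is isomorphic to the plane curve $v=0$. For a quaternary form, it is the curve of flecnodal lines of the surface $v=0$. We prove in \S2.2 that, when $b\geq 2n-4$, the elements $v$ for which $C_v$ is not a smooth curve form a hypersurface. Its equation $\Delta_{a,b}\in\Z[V_{a,b}]$ is an invariant of $\SL_n$, which we call the \emph{contact discriminant}. For ternary forms it is the usual discriminant.

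\begin{theorem}\label{thm1}
Let $n\geq3$, $a\geq0$ and $b\geq 2n-4$. For every number field $K$ and every nonzero $D\in\cO_K$, the elements $v\in V_{a,b}(\cO_K)$ with $\Delta_{a,b}(v)=D$ lie in finitely many $\SL_n(\cO_K)$-orbits.
\end{theorem}

The construction makes sense for any split, simply connected, almost simple group $G$ of rank at least $2$. Let $\lambda\ne0$ be a dominant weight. The Borel--Weil theorem attaches to it an irreducible representation $V_\lambda$, consisting of the sections of a line bundle on a flag variety $X$. Each simple root $\alpha$ with $\langle\lambda,\alpha^\vee\rangle>0$ determines a homogeneous family of lines on $X$, of some dimension $N=N(\lambda,\alpha)$. The contact curve $C_v$ consists of the pointed lines on which $v$ vanishes to order at least $N$ at the marked point. Precise definitions are in \S2.1.

Let $S$ be a finite set of places of $K$ that includes the infinite ones. We say that $v\in V_\lambda(\cO_{K,S})$ has \emph{good reduction outside $S$} if $C_v$ is a smooth curve over $\cO_{K,S}$.

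\begin{theorem}\label{thm2}
Suppose that $\langle\lambda,\alpha^\vee\rangle\geq N(\lambda,\alpha)$. Then, for all $K$ and $S$, the elements of $V_\lambda(\cO_{K,S})$ with good reduction outside $S$ lie in finitely many orbits of $\cO_{K,S}^\times\times G(\cO_{K,S})$.
\end{theorem}

A few comments on the scope of these results are in order.

\begin{remark}
{\bf (1).} The number $N(\lambda,\alpha)$ is smaller than the number of positive roots of $G$. So for each $G$, and for all but finitely many $\lambda$, Theorem \ref{thm2} applies with some $\alpha$. A version with a fixed invariant is given in Corollary \ref{cor:inv}.

\smallskip\noindent
{\bf (2).} The case of ternary forms is \cite[Theorems 1 and 2]{JS}, which we quote. Up to duality and twisting, every irreducible representation of $\GL_3$ is $V_{a,b}$ with $a\leq b$. Our theorems therefore cover all of them except the trivial, standard and adjoint representations.

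\smallskip\noindent
{\bf (3).} For $n=3$, an element of $V_{2,2}$ defines a surface with two projections to $\PP^2$. In \cite[Theorem 4]{JS}, finiteness is proved when the surface has Picard rank $2$, and modulo every prime outside $S$ it is a K3 surface on which both projections are double covers. The curve $C_v$ is the ramification curve of one projection. Thus Theorem \ref{thm2} removes the conditions on the Picard rank and on the other projection. This particular case can also be approached through Andr\'e's finiteness theorem for polarized K3 surfaces \cite{Andre}.
\end{remark}

One might hope to replace the contact discriminant by the classical discriminant $\Disc$, which vanishes when the divisor $v=0$ in $X$ is singular. Our next result shows that this is impossible in general, already for $\GL_3$ over $\Z$.

\begin{theorem}\label{thm3}
Let $n=3$ and $a\geq2$. There is an integer $D\neq0$ such that the elements $v\in V_{a,1}(\Z)$ with $\Disc(v)=D$ meet infinitely many orbits of $\C^\times\times\SL_3(\C)$. These elements all have good reduction outside a fixed finite set of primes.
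\end{theorem}

Here $b=2n-5$, so the lower bounds in Theorems \ref{thm1} and \ref{thm2} cannot be decreased by $1$ in general. For forms in $n\geq4$ variables, finiteness with the classical discriminant fixed is nevertheless expected: this is the Shafarevich conjecture for hypersurfaces, formulated by Javanpeykar and Loughran \cite{JL}. They prove it in Hodge level at most $1$, which includes plane curves. Non-density and sparsity results were obtained in \cite{LV,ELV}. We do not prove that conjecture, since Theorem \ref{thm1} concerns a different invariant when $n\geq4$.

Our proofs follow the plan of \cite{JS}. Faltings' theorem leaves finitely many possibilities for the abstract curve $C_v$, and reduction theory passes from complex orbits to integral orbits. The main work is the step in between, which is to show that the abstract curve determines the complex orbit of $v$ up to finitely many choices. In \cite{JS} this is done with the uniqueness of plane embeddings, and with the lattice theory of K3 surfaces. We instead prove an infinitesimal Torelli theorem for contact curves, using the Koszul resolution of $C_v$ and Bott's theorem. Infinitesimal Torelli theorems are used for a similar purpose in \cite{JL}. The idea of defining good reduction through a ramification locus also appears in work of Szpiro and Tucker \cite{ST} on rational functions.

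\section{The representations $V_\lambda$ and their contact curves}

In this section we define contact curves, construct the contact discriminant, and prove the vanishing results needed in \S3.

\subsection{Contact curves corresponding to elements in $V_\lambda$}

Let $G$ be a split, simply connected, almost simple group over $\Z$ of rank at least $2$. For a weight $\nu$ and a simple root $\gamma$, write $\nu_\gamma=\langle\nu,\gamma^\vee\rangle$. Let $I(\nu)$ be the set of simple roots $\gamma$ with $\nu_\gamma\neq0$.

For a set $I$ of simple roots, let $F_I$ be the flag variety whose Picard group is spanned by the fundamental weights $\omega_\gamma$ with $\gamma\in I$. We write $\cO(\nu)$ for its line bundles, normalized so that dominant weights give globally generated bundles. If $I$ is nonempty then $\dim F_I\geq2$, with equality only when $G=\SL_3$ and $F_I=\PP^2$.

Fix a dominant weight $\lambda\neq0$ and a root $\alpha\in I(\lambda)$. The set $I(\alpha)$ consists of $\alpha$ and its neighbours in the Dynkin diagram. Put $I=I(\lambda)\cup I(\alpha)$ and
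\[
X=F_{I(\lambda)},\qquad F=F_I,\qquad B=F_{I\setminus\{\alpha\}},\qquad N=\dim B,\qquad b=\lambda_\alpha .
\]
The projection $\pi:F\to B$ is a $\PP^1$-bundle with relative tangent bundle $\cO(\alpha)$. Its fibres map to the lines on $X$ mentioned in the introduction. We set
\[
V=V_\lambda=H^0(X,\cO(\lambda))=H^0(F,\cO(\lambda)).
\]
Taking $G=\SL_n$, $\lambda=b\omega_1+a\omega_2$ and $\alpha=\alpha_1$ gives $V_{a,b}$. In that case $B$ is the Grassmannian of lines and $N=2n-4$.

Let $\cE$ be the bundle of principal parts of order $N-1$ of $\cO(\lambda)$ along the fibres of $\pi$. It has rank $N$, whereas $\dim F=N+1$. Each $v\in V$ gives a section $j(v)$ of $\cE$, and $C_v$ is defined to be its zero scheme. We call $v$ \emph{nondegenerate} if $j(v)$ is transverse to the zero section, so that $C_v$ is smooth of dimension $1$ at each of its points. Since $F$ is proper, the nondegenerate elements form an open subscheme $U\subset V$ over $\Z$. It is stable under $\widetilde G=\Gm\times G$, where $\Gm$ acts by scaling. Good reduction outside $S$ means that $v\in U(\cO_{K,S})$.

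If $\dim X=2$, then $V$ is a space of ternary forms. In this case $v$ is nondegenerate exactly when the plane curve $v=0$ is smooth, and $C_v$ is then the graph of its Gauss map. We exclude this case for now.

\medskip
\noindent\emph{Until the end of \S3.1 we work over $\C$, and we assume that $b\geq N$ and $\dim X\geq3$.}
\medskip

Put $e=b-N+1\geq1$, and let $\cW=\pi_*\cO(\omega_\alpha)$, a bundle of rank $2$ on $B$.

\begin{lemma}\label{lem:jets}
The sections $j(v)$ generate $\cE$, and
\[
\cE\cong\pi^*\Sym^{N-1}\cW\otimes\cO\bigl(\lambda-(N-1)\omega_\alpha\bigr).
\]
In particular, $U$ is nonempty.
\end{lemma}

\begin{proof}
Restriction to a fibre of $\pi$ maps $V$ to the space of binary forms of degree $b$. This map is nonzero and $\SL_2$-equivariant, and hence surjective. So the $j(v)$ generate $\cE$, and $U\neq\emptyset$ by Bertini's theorem.

Taking all partial derivatives of order $N-1$ gives a $\GL(W)$-equivariant map
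\[
\Sym^bW\otimes\cO\longrightarrow\Sym^{N-1}W\otimes\cO(e)
\]
on a projective line with $H^0(\cO(1))=W$. By Euler's identity, its kernel at a point consists of the forms vanishing there to order at least $N$. It therefore identifies the target with the bundle of principal parts of $\cO(b)$. Applying this to the fibres of $\pi$ gives the isomorphism.
\end{proof}

\subsection{The contact discriminant of $V_{a,b}$}

\begin{proposition}\label{prop:disc}
For $V=V_{a,b}$, every irreducible component of $V\setminus U$ has codimension $1$, and $V\setminus U$ is nonempty.
\end{proposition}

\begin{proof}
Let $\cN\subset F\times V$ be the set of pairs $(o,v)$ such that $j(v)$ vanishes at $o$ and its differential there has rank less than $N$. Then $V\setminus U$ is the image of $\cN$. The differential is an $N\times(N+1)$ matrix, so every component of a fibre $\cN_o\subset V$ has codimension at most $N+2$. The components of $\cN$ are swept out by those of $\cN_o$ under $G$, and so have dimension at least $\dim V-1$. Suppose that a component contains a pair $(o,v)$ such that $o$ is an isolated singular point of the curve $C_v$. Then the component is generically finite over its image, which is therefore a hypersurface.

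Take affine coordinates $t,y_1,\ldots,y_{n-2}$ on $\PP^{n-1}$, and write lines as $y_i=p_i+q_it$. Let $o$ be the point $t=0$ on the line $p=q=0$. An element of $V$ becomes a polynomial $f(t,p,q)$. Every polynomial of degree at most $b$ in $t$ and the $y_i$ occurs. If $a\geq1$, so do the products of these with any one of the $p_i$ or $q_i$.

We have $o\in C_v$ exactly when $f(t,0,0)=ct^N+O(t^{N+1})$ for some $c$. In that case $v\in\cN_o$ exactly when some nonzero linear functional $\phi$ on $A=\C[t]/(t^N)$ kills
\begin{equation}\label{eq:partials}
ct^{N-1},\qquad \frac{\partial f}{\partial p_i}(t,0,0),\qquad \frac{\partial f}{\partial q_i}(t,0,0)\qquad(1\leq i\leq n-2).
\end{equation}
If $a\geq1$, then $c$ and these $N$ partial derivatives in $A$ can be prescribed independently. If $a=0$, the partial derivatives are $g_i$ and $tg_i$, where $c$ and the $g_i\in A$ can be prescribed independently. The functionals $g\mapsto\phi(g)$ and $g\mapsto\phi(tg)$ are independent unless $\phi$ is a multiple of the constant term $\phi_0$.

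Divide the projective space of functionals as follows. Let $\Sigma_1$ be given by $\phi(t^{N-1})\neq0$. Let $\Sigma_3$ be $\{\phi_0\}$ if $a=0$, and empty otherwise. Let $\Sigma_2$ be the rest. Over each $\Sigma_i$, the conditions \eqref{eq:partials} on $v$ are linear of constant rank. Hence $\cN_o$ is the union of corresponding irreducible (or empty) sets $Z_1,Z_2,Z_3$.

Suppose that $a=0$, so that $n\geq4$. Then $Z_3$ has codimension $N+n-2$, so it is not a component if $n\geq5$. If $n=4$, it sweeps out the singular quaternary forms, because a singular point of a surface lies on a line with contact of order at least $4$ there. These forms make up a hypersurface.

It remains to find an element in each of $Z_1$ and $Z_2$ whose contact curve has a node at $o$. In the examples below $f$ has degree $N$ in $t$. So $C_v$ consists of the $(\tau,p,q)$ for which $f$ equals its $t^N$-coefficient times $(t-\tau)^N$. Comparing coefficients eliminates all but two variables and leaves one equation.

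For $a\geq1$, list the $p_i,q_i$ as $u_1,\ldots,u_N$, with $p_1,q_1$ last.
\begin{itemize}
\item The polynomial $u_1+u_2t+\cdots+u_{N-1}t^{N-2}+u_Nt^N$ lies in $Z_1$, with $\phi$ the coefficient of $t^{N-1}$. The remaining equation is $u_N\tau=0$.
\item The polynomial $t^N+q_1y_1+\sum_{i=1}^{N-2}u_it^i$ lies in $Z_2$, with $\phi=\phi_0$. The remaining equation is $p_1q_1=0$ if $N\geq4$, and $4p_1q_1=q_1^4$ if $N=2$.
\end{itemize}
For $a=0$, put $R=\sum_{i=3}^{n-2}t^{2i-3}y_i$.
\begin{itemize}
\item The polynomial $(1+t^{N-1})y_1+ty_2+R$ lies in $Z_1$, with $\phi$ the coefficient of $t^{N-1}$ minus $\phi_0$. The remaining equation is $q_1\tau(N+\tau^{N-1})=0$.
\item The polynomial $t^N+y_1+ty_2^2+R$ lies in $Z_2$, with $\phi$ the coefficient of $t^2$. The remaining equation is $p_2q_2=0$ if $N\geq6$, and $16p_2q_2=3q_2^4$ if $N=4$.
\end{itemize}
Each of these equations defines a node at the origin.
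\end{proof}

The hypersurface $V\setminus U$ is defined over $\Q$, and we let $\Delta_{a,b}\in\Z[V_{a,b}]$ be its primitive squarefree equation. This polynomial is unique up to sign and homogeneous. It is $\SL_n$-invariant because $\SL_n$ has no nontrivial characters. For ternary forms, the same definition gives the usual discriminant.

\subsection{Cohomology of the Koszul complex}

For $1\leq k\leq N$, put $\cA_k=\bigwedge^k\cE^\vee$. We first reduce the cohomology of the twists $\cA_k(\mu)=\cA_k\otimes\cO(\mu)$ to that of line bundles.

\begin{lemma}\label{lem:reduce}
Let $\mu$ be a weight with $I(\mu)\subset I$, and put $d=ke-\mu_\alpha$.
\begin{enumerate}
\item[\rm(a)] If $d\geq1$, then $H^i(F,\cA_k(\mu))$ is a direct sum of groups $H^i(F,\cO(-\nu))$, where
\[
\nu=k\lambda-J\alpha-\mu,\qquad \nu_\alpha\geq2,\qquad J\geq\tbinom k2 .
\]
The sum is empty if $d=1$.
\item[\rm(b)] If $d\leq0$, then $H^i(F,\cA_k(\mu))$ is a direct sum of groups $H^{i+1}(F,\cO(-\nu))$, where
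\[
\nu=k\lambda-J\alpha-\mu,\qquad \nu_\alpha\geq2,\qquad J\geq\tbinom k2+d-1 .
\]
\end{enumerate}
In both cases $J$ is an integer.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:jets}, $\cA_k(\mu)$ is the tensor product of $\pi^*\bigwedge^k\Sym^{N-1}\cW^\vee$ with a line bundle of degree $-d$ on the fibres. So only $R^1\pi_*$ can be nonzero in case (a), only $\pi_*$ can be nonzero in case (b), and both vanish if $d=1$. By complete reducibility for $\GL_2$, the direct image is a sum of twists of bundles $\Sym^c\cW$ by line bundles. Each summand equals $R^1\pi_*\cO(-\nu)$ for a weight $\nu$ with $\nu_\alpha=c+2$. The Leray spectral sequence now gives the stated degrees.

To identify $\nu$, we compare the weights of these homogeneous bundles, normalized so that $\cO(\theta)$ has weight $\theta$. If $\theta_\alpha\geq0$, the weights of $\pi_*\cO(\theta)$ are $\theta-i\alpha$ for $0\leq i\leq\theta_\alpha$. If $\theta_\alpha<0$, the weights of $R^1\pi_*\cO(\theta)$ are $\theta+i\alpha$ for $0<i<-\theta_\alpha$. The weights of $\cE$ are $\lambda-i\alpha$ for $0\leq i<N$, so those of $\cA_k(\mu)$ are $\mu-k\lambda+J'\alpha$ with $J'\geq\binom k2$. The weights of its direct image are of the same form, with $J'\geq\binom k2+1$ in case (a) and $J'\geq\binom k2+d$ in case (b). As $-\nu+\alpha$ is one of them, the lemma follows.
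\end{proof}

We use two standard facts about line bundles. The first is part of Bott's theorem \cite{Bott}. The second is Kodaira vanishing on $F_{I(\nu)}$.
\begin{enumerate}
\item[(B)] If $H^i(F,\cO(-\nu))\neq0$, then exactly $i$ positive coroots $\gamma^\vee$ satisfy $\langle\nu,\gamma^\vee\rangle\geq\hgt(\gamma^\vee)$, where $\hgt$ denotes the height.
\item[(K)] If $\nu$ is dominant, then $H^i(F,\cO(-\nu))=0$ for $i\neq\dim F_{I(\nu)}$.
\end{enumerate}
Most of the weights that we meet are dominant. The next lemma deals with the main exception.

\begin{lemma}\label{lem:nondom}
Let $k\geq2$ and $i\geq0$ satisfy $\binom{k+1}2+i\leq N+1$, and put $\nu=(k-1)\lambda+i\alpha$. Then $H^k(F,\cO(-\nu))=0$.
\end{lemma}

\begin{proof}
Let $r=\dim F_{\{\alpha\}}$, which is the number of positive coroots involving $\alpha^\vee$. Let $L$ be a Levi factor of the stabilizer of a point of $F_{\{\alpha\}}$. It acts on the tangent space at that point with finite kernel, so it has at most $\binom r2$ positive roots. Hence
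\begin{equation}\label{eq:chain}
\tbinom{k+1}2+i\;\leq\;\dim F\;\leq\;\#\{\text{positive roots of }G\}\;\leq\;\tbinom{r+1}2 .
\end{equation}

First let $i=0$. By (K), we need only rule out $k=\dim X$. In that case $k\geq r$, so equality holds throughout \eqref{eq:chain}. It follows that $I(\lambda)=\{\alpha\}$ and that every other simple root is a neighbour of $\alpha$. The neighbours are then the only positive roots of $L$, and there are at most $r-1$ of them. Thus $\binom r2\leq r-1$, which contradicts $r=\dim X\geq3$.

Now let $i\geq1$, so that $k+1\leq r$ and $N\geq3$. The heights of the positive coroots involving $\alpha^\vee$ fill an interval of integers starting at $1$. Choose $k+1$ of these coroots with the smallest heights, all of which are at most $k+1$. By (B), it suffices to show that $\langle\nu,\gamma^\vee\rangle\geq\hgt(\gamma^\vee)$ for each chosen $\gamma^\vee$.

Let $c\geq1$ be the coefficient of $\alpha^\vee$ in $\gamma^\vee$. Then $\langle\alpha,\gamma^\vee\rangle\geq-c$. Indeed, if $\langle\alpha,\gamma^\vee\rangle=-m\leq-2$, then $|\alpha|^2=m|\gamma|^2$, and so $c$ is $m$ times the coefficient of $\alpha$ in $\gamma$. Therefore
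\[
\langle\nu,\gamma^\vee\rangle\;\geq\;c\bigl((k-1)b-i\bigr)\;\geq\;N-i\;\geq\;\tbinom{k+1}2-1 .
\]
This suffices unless $k=2$ and $\gamma^\vee$ has height $3$. In that case $\alpha$ has a single neighbour $\beta$. The coroot $\gamma^\vee$ is then $2\alpha^\vee+\beta^\vee$, or $\alpha^\vee+2\beta^\vee$, or $\alpha^\vee+\beta^\vee+\delta^\vee$ for a third simple root $\delta$. In these three cases $-\langle\alpha,\beta^\vee\rangle$ is at most $3$, $1$ and $2$ respectively. So $\langle\alpha,\gamma^\vee\rangle\geq0$, and $\langle\nu,\gamma^\vee\rangle\geq b\geq3$.
\end{proof}

Let $\sigma=\sum_{\gamma\in I\setminus\{\alpha\}}\omega_\gamma$. Then $\cO(\sigma)$ is the pullback of a very ample line bundle on $B$.

\begin{proposition}\label{prop:vanish}
The following hold on $F$ for $1\leq k\leq N$.
\begin{enumerate}
\item[\rm(1)] $H^i(\cA_k)=0$ for $i\leq\min(k+1,N)$.
\item[\rm(2)] $H^k(\cA_k(\sigma))=0$.
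\item[\rm(3)] $H^{k-1}(\cA_k(2\sigma))=0$.
\item[\rm(4)] $H^{k-1}(\cA_k(\lambda))=0$ if $k\geq2$, and $\dim H^0(\cA_1(\lambda))\leq1$.
\item[\rm(5)] $H^k(\cA_k(\alpha))=0$ if $N\geq3$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\gamma\in I\setminus\{\alpha\}$, the integers $\lambda_\gamma$ and $-\alpha_\gamma$ are nonnegative and not both zero. Consider a weight $\nu=p\lambda-q\alpha-s\sigma$ with $\nu_\alpha>0$ and $s\geq0$. From (K) we obtain three rules.
\begin{enumerate}
\item[(i)] If $p,q\geq s$, then $\nu$ is dominant and nonzero, so $\cO(-\nu)$ has no cohomology in degrees $\leq1$.
\item[(ii)] If $p>s$ and $q\geq s$, then also $I(\nu)\supset I(\lambda)$, so there is none in degrees $\leq2$.
\item[(iii)] If $p,q>s$, then $\cO(\nu)$ is ample, so there is none in degrees $\leq N$.
\end{enumerate}
We apply these to the weights in Lemma \ref{lem:reduce}. Parts (1)--(3) fall under case (a) of that lemma. Fix a neighbour $\beta$ of $\alpha$.

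\smallskip
(1) Here $\nu=k\lambda-J\alpha$. Use (ii) if $k=1$, and (iii) if $k\geq2$.

\smallskip
(2) Here $\nu=k\lambda-J\alpha-\sigma$. Use (iii) if $k\geq3$, use (ii) if $k=2$, and use (i) if $k=1$ and $J\geq1$. The weight $\nu=\lambda-\sigma$ remains. It occurs only if $e\geq2$, in which case $b\geq3$ and $\langle\nu,\alpha^\vee+\beta^\vee\rangle\geq2$. Applying (B) with the coroots $\alpha^\vee$ and $\alpha^\vee+\beta^\vee$ gives $H^1(\cO(-\nu))=0$.

\smallskip
(3) Here $\nu=k\lambda-J\alpha-2\sigma$. The case $k=1$ is clear, as $\nu_\alpha>0$. Use (iii) if $k\geq3$, and (i) if $k=2$ and $J\geq2$. The remaining weight $\nu=2\lambda-\alpha-2\sigma$ satisfies
\[
\langle\nu,\alpha^\vee+\beta^\vee\rangle\geq2(b+\lambda_\beta)-3 .
\]
We have $b+\lambda_\beta\geq3$, since $b=2$ forces $G=\SL_3$, and then $\dim X\geq3$ forces $\lambda_\beta\geq1$. So (B) again gives $H^1(\cO(-\nu))=0$.

\smallskip
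(4) The bundle $\cA_1(\lambda)$ is filtered by the line bundles $\cO(i\alpha)$ with $0\leq i<N$, and only the first has sections. For $k\geq2$ we have $\nu=(k-1)\lambda-J\alpha$, and (iii) applies if $J\geq1$. Otherwise we are in case (b), and $i=-J\geq0$ satisfies
\[
i\;\leq\;1-(ke-b)-\tbinom k2\;=\;N-(k-1)e-\tbinom k2\;\leq\;N+1-\tbinom{k+1}2 .
\]
The group in question is $H^k(\cO(-\nu))$, which vanishes by Lemma \ref{lem:nondom}.

\smallskip
(5) Here $\nu=k\lambda-(J+1)\alpha$ and $d=ke-2$. In case (a), use (iii). In case (b) we have $k\leq2$, so the relevant degree $k+1$ is at most $N$. Moreover $J+1\geq\binom k2+ke-2$. So (iii) applies unless $k=1$ and $\nu$ is $\lambda$ or $\lambda+\alpha$. For these two weights, Lemma \ref{lem:nondom} gives $H^2(\cO(-\nu))=0$.
\end{proof}

\section{Finiteness results for $V_\lambda$}

We now prove Theorems \ref{thm1} and \ref{thm2}.

\subsection{Finiteness of complex orbits with a fixed contact curve}

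We keep the assumptions $b\geq N$ and $\dim X\geq3$, and write $\fg$ for the Lie algebra of $G$. This subsection is devoted to the following result.

\begin{theorem}\label{thm:torelli}
For $v\in U(\C)$, the curve $C_v$ is connected, its genus is at least $2$ and independent of $v$, and the stabilizer of $v$ in $\widetilde G(\C)$ is finite. The elements of $U(\C)$ whose contact curve is isomorphic to a given curve lie in finitely many $\widetilde G(\C)$-orbits.
\end{theorem}

Fix $v\in U(\C)$ and write $C=C_v$. The ideal sheaf of $C$ has the Koszul resolution
\begin{equation}\label{eq:koszul}
0\to\cA_N\to\cdots\to\cA_1\to\cI_C\to0 .
\end{equation}
Thus $h^i(\cI_C(\mu))\leq\sum_k h^{i+k-1}(\cA_k(\mu))$, and Proposition \ref{prop:vanish} gives
\begin{gather}
H^0(\cI_C)=H^1(\cI_C)=0,\qquad H^1(\cI_C(\sigma))=0,\qquad H^0(\cI_C(2\sigma))=0,\label{eq:ideal1}\\
H^0(\cI_C(\lambda))=\C v,\qquad H^1(\cI_C(\alpha))=0\ \text{ if }N\geq3.\label{eq:ideal2}
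\end{gather}
Define the weight $\kappa$ by $\cO(\kappa)=K_F\otimes\det\cE$. By adjunction, $\cO(\kappa)$ restricts to the canonical bundle of $C$.

\begin{lemma}\label{lem:genus}
The weight $\kappa-\sigma$ is dominant, and $C$ is connected of genus at least $2$.
\end{lemma}

\begin{proof}
By \eqref{eq:ideal1} we have $H^0(\cO_C)=\C$, so $C$ is nonempty and connected. The weight of $\det\cE$ is $N\lambda-\binom N2\alpha$, so $\kappa_\alpha=Ne-2\geq0$. For $\gamma\in I\setminus\{\alpha\}$ we have
\[
\kappa_\gamma=N\lambda_\gamma-\tbinom N2\alpha_\gamma-\iota_\gamma ,
\]
where $\iota_\gamma$ is the Fano index of a fibre of $F\to F_{I\setminus\{\gamma\}}$. If $N\geq3$, then $G\neq\SL_3$, so this fibre has dimension at most $N-2$. Hence $\iota_\gamma\leq N-1$ and $\kappa_\gamma\geq1$. If $N=2$, then $\kappa_\gamma=2\lambda_\gamma-1\geq1$. So $\kappa-\sigma$ is dominant.

In particular $\deg K_C\geq\deg\cO_C(\sigma)\geq0$. Thus $C$ is not rational, and so it is not a fibre of $\pi$. It follows that $\deg\cO_C(\sigma)>0$, and hence $\deg K_C>0$.
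\end{proof}

Put $M=H^0(F,\cO(\sigma))$, and let $B\subset\PP$ be the projective embedding defined by $M$. By \eqref{eq:ideal1}, every quadric containing $\pi(C)$ contains $B$. In particular, $\pi(C)$ lies in no hyperplane.

\begin{lemma}\label{lem:fields}
Every section of $\pi^*T_B|_C$ is the restriction of a vector field on $B$.
\end{lemma}

\begin{proof}
Pull back the Euler sequence of $\PP$ to $C$:
\[
0\to\cO_C\to M^\vee\otimes\cO_C(\sigma)\to\pi^*T_\PP|_C\to0 .
\]
The connecting maps of the Koszul resolution give a commutative square
\[
\begin{array}{ccc}
H^1(C,\cO_C)&\longrightarrow&M^\vee\otimes H^1(C,\cO_C(\sigma))\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^{N+1}(F,\cA_N)&\longrightarrow&M^\vee\otimes H^{N+1}(F,\cA_N(\sigma)).
\end{array}
\]
The left map is injective, because $H^1(\cO_F)=0$ and $H^{k+1}(\cA_k)=0$ for $k<N$. The bottom map is Serre dual to the multiplication map $M\otimes H^0(\cO(\kappa-\sigma))\to H^0(\cO(\kappa))$. This multiplication map is nonzero by Lemma \ref{lem:genus}, and its target is irreducible, so it is surjective. Hence the bottom map is injective, and so is the top one.

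By \eqref{eq:ideal1}, $M$ surjects onto $H^0(\cO_C(\sigma))$. Every section of $\pi^*T_\PP|_C$ therefore comes from a linear vector field $\xi\in M^\vee\otimes M$. Suppose that the section takes values in $\pi^*T_B$. If $Q$ is a quadratic form vanishing on $B$, then its derivative $\xi Q$ vanishes on $\pi(C)$, and hence on $B$. The homogeneous ideal of $B$ is generated by quadrics, by a theorem of Kostant (see \cite{Ram}). So $\xi$ is tangent to $B$.
\end{proof}

We can now prove the infinitesimal Torelli theorem.

\begin{proposition}\label{prop:KS}
The kernel of the Kodaira--Spencer map $V\to H^1(C,T_C)$ of the family of contact curves at $v$ is $\C v+\fg v$.
\end{proposition}

\begin{proof}
The kernel clearly contains $\C v+\fg v$. The differential of $j(v)$ gives the normal sequence
\[
0\to T_C\to T_F|_C\to\cE|_C\to0,
\]
and up to sign the Kodaira--Spencer class of $w\in V$ is the coboundary of $j(w)|_C$. If this class vanishes, then $j(w)|_C$ is the image of some $\eta\in H^0(T_F|_C)$. By Lemma \ref{lem:fields}, the image of $\eta$ in $\pi^*T_B|_C$ extends to a vector field $\xi$ on $B$.

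We claim that $\xi$ comes from $\fg$. This is clear if $N=2$, since then $B=\PP^2$ and $G=\SL_3$. Let $N\geq3$. The obstruction to lifting $\xi$ to $F$ lies in $H^1(F,\cO(\alpha))$. Its restriction to $C$ vanishes, because $\eta$ is a lift there. So it is zero by \eqref{eq:ideal2}. Since $G$ is almost simple and $F$ has Picard rank at least $2$, we have $H^0(F,T_F)=\fg$ by \cite{Dem}. This proves the claim.

After changing $w$ by an element of $\fg v$, we may thus assume that $\eta$ is tangent to the fibres of $\pi$. Applying the projection $\cE\to\cO(\lambda)$, we find that $w|_C$ is the derivative of $v$ along $\eta$. Since $N\geq2$, the derivative of $v$ along the fibres vanishes on $C$. Hence $w|_C=0$, and \eqref{eq:ideal2} gives $w\in\C v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
The assertions about $C_v$ follow from Lemma \ref{lem:genus} and the connectedness of $U$.

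Suppose that $\xi\in\fg$ satisfies $\xi v\in\C v$. Then $\xi$ is tangent to $C$, and it vanishes on $C$ because the genus is at least $2$. The connected set $\pi(C)$ therefore lies in a single eigenspace of $\xi$. As $\pi(C)$ spans $\PP$, the element $\xi$ acts on $M$ by a scalar, and so $\xi=0$. Thus stabilizers are finite, and all orbits in $U$ have dimension $\dim\widetilde G$.

The elements of $U$ with a given abstract contact curve form a fibre of the morphism from $U$ to the coarse moduli space of curves. Let $Y$ be an irreducible component of this fibre, with its reduced structure. Over a smooth dense open subset of $Y$, the family of curves becomes trivial after an \'etale base change. The Kodaira--Spencer map thus kills the tangent space to $Y$ at a general point. Proposition \ref{prop:KS} gives $\dim Y\leq\dim\widetilde G$, so the fibre contains only finitely many orbits.
\end{proof}

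\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We need two arithmetic results. The first is Faltings' theorem. The second is Borel's $S$-arithmetic version of a theorem of Borel and Harish-Chandra \cite{BHC}.

\begin{theorem}[\cite{Faltings}]\label{thm:faltings}
Given $K$, $S$ and $g\geq2$, only finitely many isomorphism classes of smooth projective geometrically connected curves of genus $g$ over $K$ have good reduction outside $S$.
\end{theorem}

\begin{theorem}[{\cite[\S8]{Borel}}]\label{thm:borel}
Let $H$ be a reductive matrix group over $K$, let $W$ be a representation of $H$ over $K$, and let $w\in W(K)$ have Zariski closed orbit. Let $\Lambda\subset W(K)$ be an $\cO_{K,S}$-lattice stable under $H(\cO_{K,S})$. Then $\Lambda\cap H(\overline K)w$ is a finite union of $H(\cO_{K,S})$-orbits.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $\dim X=2$, the result is \cite[Theorem 2]{JS}, since the scalar matrices and $\SL_3(\cO_{K,S})$ generate a subgroup of finite index in $\GL_3(\cO_{K,S})$.

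Let $\dim X\geq3$. By Theorems \ref{thm:torelli} and \ref{thm:faltings}, the set $U(\cO_{K,S})$ meets only finitely many geometric orbits of $\widetilde G$. Let $Y$ be one of them. It contains a $K$-point, so it is defined over $K$. It is closed in $U_K$, because all orbits in $U_K$ have the same dimension. It is also affine, being a quotient of $\widetilde G$ by a finite group. Hence there is an equivariant closed embedding $\psi:Y\to W$ into a representation of $\widetilde G$ over $K$.

Let $\mathcal Y$ be the closure of $Y$ in $U_{\cO_{K,S}}$. This is a scheme of finite type over $\cO_{K,S}$ with generic fibre $Y$, and $\mathcal Y(\cO_{K,S})=U(\cO_{K,S})\cap Y(K)$. The coordinates of $\psi$ become regular on $\mathcal Y$ after multiplication by a nonzero integer. So $\psi$ maps $\mathcal Y(\cO_{K,S})$ into an $\cO_{K,S}$-lattice, which we may take to be $\widetilde G(\cO_{K,S})$-stable. Theorem \ref{thm:borel} completes the proof.
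\end{proof}

\begin{corollary}\label{cor:inv}
Suppose that $b\geq N$ and $\dim X\geq3$. Let $P\in\Z[V]$ be a nonconstant homogeneous $G$-invariant that vanishes on $V(\C)\setminus U(\C)$, and let $D\in K^\times$. Then the elements $v\in V(\cO_{K,S})$ with $P(v)=D$ lie in finitely many $G(\cO_{K,S})$-orbits.
\end{corollary}

\begin{proof}
The scheme $\{P\neq0\}\setminus U$ has finite type over $\Z$ and has no complex points. It therefore lies over finitely many primes. So all the elements in question have good reduction outside one finite set of places, and by Theorem \ref{thm2} they lie in finitely many $\widetilde G(\overline K)$-orbits. The equation $P(v)=D$ determines the scalar up to a root of unity of bounded order. Hence they lie in finitely many $G(\overline K)$-orbits. All $G$-orbits in the closed subvariety $\{P=D\}$ have dimension $\dim G$, so they are closed in $V$. Now apply Theorem \ref{thm:borel}.
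\end{proof}

Such invariants $P$ always exist. Indeed, the generic stabilizer is finite, so a general $G$-orbit is closed by Popov's criterion \cite{Popov}. It is then separated from the closed cone $V\setminus U$ by a homogeneous invariant.

\begin{proof}[Proof of Theorem \ref{thm1}]
If $(n,a)\neq(3,0)$, apply Corollary \ref{cor:inv} with $P=\Delta_{a,b}$ and with $S$ the set of infinite places. If $(n,a)=(3,0)$, then \cite[Theorem 1]{JS} gives finiteness under $\GL_3(\cO_K)$. A matrix relating two forms of the same nonzero discriminant has a root of unity as its determinant, so finiteness under $\SL_3(\cO_K)$ follows.
\end{proof}

\section{Infinitely many $\GL_3$-orbits on $V_{a,1}$}

In this section we prove Theorem \ref{thm3}. Let $n=3$ and $a\geq2$. Then $X=F$ is the hypersurface $\sum x_iz_i=0$ in $\PP^2\times\PP^2$, and $\pi$ is the projection to the plane $B$ with coordinates $z_i$.

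An element of $V_{a,1}$ has the form $v=\sum A_i(z)x_i$, where the $A_i$ are forms of degree $a$. It corresponds equivariantly to the twisted vector field $\sum A_i\,\partial/\partial z_i\in H^0(T_B(a-1))$. The zero scheme $Z_v$ of this field is the locus where $(A_1,A_2,A_3)$ is proportional to $z$. Since $v$ is linear on the fibres of $\pi$, we have $C_v=\pi^{-1}(Z_v)$.

Locally over $B$, the surface $v=0$ has an equation $h_0t_0+h_1t_1=0$, where $[t_0:t_1]$ is the fibre coordinate and $h_0,h_1$ define $Z_v$. So over $\C$ the following are equivalent: the surface is smooth; the scheme $Z_v$ is finite and reduced; the element $v$ is nondegenerate.

The singular surfaces form the dual variety of $F$, which is irreducible. It is a hypersurface, since some surface in the system has an ordinary double point. In the coordinates of \S2.2, one example is $p_1^2+tq_1=0$. We write $\Disc\in\Z[V_{a,1}]$ for the primitive equation of this hypersurface. It is a relative invariant of $\GL_3$.

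\begin{lemma}\label{lem:family}
Put $w(s_1,s_2)=s_1(z_1^a-z_3^a)x_1+s_2(z_2^a-z_3^a)x_2$.
\begin{enumerate}
\item[\rm(a)] We have $\Disc(w(s_1,s_2))=c\,(s_1s_2)^m$ for some $c\neq0$ and some integer $m$.
\item[\rm(b)] Each orbit of $\C^\times\times\SL_3(\C)$ contains $w(s,s^{-1})$ for only finitely many $s\in\C^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_1s_2\neq0$. In the chart $z_3=1$, the zero scheme is $z_1^a=z_2^a=1$. In the chart $z_1=1$, it is given near the line $z_3=0$ by
\[
z_3=z_2(s_2z_2^{a-1}-s_1)=0,
\]
and the chart $z_2=1$ is symmetric to this one. These schemes are finite and reduced. So the polynomial $\Disc(w(s_1,s_2))$ has no zeros on $(\C^\times)^2$, and is therefore a nonzero monomial. Interchanging the indices $1$ and $2$ shows that its two exponents are equal. This proves (a).

At a simple zero of a twisted vector field, the linear part is defined up to conjugation and scaling. The ratios of its eigenvalues, taken over all the zeros, thus form a finite set depending only on the orbit. For $w(s,s^{-1})$, the zero $[1:1:1]$ contributes the ratio $s^2$. This proves (b).
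\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\epsilon$ be a power of $3+2\sqrt2$. Define $A_1,A_2\in\Z[z_1,z_2,z_3]$ by
\[
A_1+\sqrt2\,A_2=\epsilon\bigl((z_1+\sqrt2\,z_2)^a-z_3^a\bigr),
\]
and put $v_\epsilon=A_1x_1+A_2x_2\in V_{a,1}(\Z)$. Keep $x_3$ and $z_3$, and make the change of coordinates
\[
z_1'=z_1+\sqrt2\,z_2,\quad z_2'=z_1-\sqrt2\,z_2,\quad
x_1'=\frac{x_1}2+\frac{x_2}{2\sqrt2},\quad x_2'=\frac{x_1}2-\frac{x_2}{2\sqrt2}.
\]
This preserves $\sum x_iz_i$ and does not depend on $\epsilon$. Since the conjugate of $\epsilon$ is $\epsilon^{-1}$, it turns $v_\epsilon$ into $w(\epsilon,\epsilon^{-1})$. By Lemma \ref{lem:family}, $\Disc(v_\epsilon)$ is a nonzero integer $D$ independent of $\epsilon$, and the $v_\epsilon$ meet infinitely many orbits of $\C^\times\times\SL_3(\C)$.

Finally, $\Disc$ vanishes on every degenerate element of $V_{a,1}(\C)$. As in the proof of Corollary \ref{cor:inv}, all integral elements of discriminant $D$ therefore have good reduction outside a fixed finite set of primes.
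\end{proof}

\end{document}
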